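\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{ex}[thm]{Example}

\newcommand{\bA}{\mathbb{A}}\newcommand{\bC}{\mathbb{C}}\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}\newcommand{\cF}{\mathcal{F}}\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}\newcommand{\cN}{\mathcal{N}}\newcommand{\cO}{\mathcal{O}}
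\newcommand{\cP}{\mathcal{P}}\newcommand{\cQ}{\mathcal{Q}}\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}\newcommand{\cV}{\mathcal{V}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\sst}{\mathrm{ss}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Isom}{Isom}

\title{Projective moduli of polarized good minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct moduli spaces for good minimal models of arbitrary Kodaira dimension, polarized by a divisor class. Semistability is defined by test configurations and holds for every klt model. The semistable objects have a separated good moduli space whose irreducible components are projective. As an application, we obtain canonical modular compactifications of Viehweg's moduli spaces of polarized manifolds, with no choice of a divisor or of a linear series.
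\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every projective manifold that is not uniruled is expected to be birational to a good minimal model, that is, to a mildly singular variety $X$ with $K_X$ semiample. The classification of such manifolds therefore leads to the moduli problem for good minimal models. When $K_X$ is ample, this problem is solved by the theory of KSBA stable varieties \cite{Kol23}. Otherwise one has to add a polarization $L$. Viehweg proved that polarized manifolds $(X,L)$ with $K_X$ semiample have quasi-projective moduli spaces \cite{Vie95}. These are rarely compact, and one would like to compactify them by degenerate pairs $(X,L)$ of the same kind.

Geometric Invariant Theory (GIT) does this for curves, by the work of Gieseker and Caporaso \cite{Cap94}. In higher dimension the GIT limits depend on the embedding and need not stabilize \cite{WX14}. Halpern-Leistner, Fernandez Herrero, Jones and Ramkumar \cite{HFJR} proved that the moduli space of equidimensional branchvarieties is projective, and used it in place of the Hilbert scheme to construct projective moduli spaces of varieties with an ample linear series. In those spaces the linear series remains part of the data. The same authors suggest that moduli spaces beyond the general type and Fano cases may require a notion other than K-semistability.

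The other known method replaces $L$ by a divisor $D\in|L|$ and takes KSBA limits of $(X,\varepsilon D)$. It goes back to Alexeev's work on abelian varieties \cite{Ale02}. It was developed for Calabi--Yau varieties by Koll\'ar and Xu \cite{KX20}, and for all good minimal models by Birkar \cite{Bir22}. This changes the moduli problem, unless a divisor can be selected by some rule, as in \cite{AE23, FDR26}. For polarization by a line bundle, Birkar remarks that the moduli space ``usually cannot be compactified in a `meaningful way'\,'' \cite[\S1]{Bir22}. Jiang has recently shown that the normalized moduli space of polarized klt good minimal models is quasi-projective \cite{Jia26}, but this space is not proper in general.

We show that such a compactification exists in every dimension and every Kodaira dimension, and that it is canonical.

A \emph{polarized minimal model} is a pair $(X,L)$, where $X$ is projective and semi-log canonical (slc), $K_X$ is semiample with contraction $f\colon X\to Z$, and $L$ is an $f$-ample $\bQ$-Cartier divisorial sheaf. We also require $L$ to be generated over $Z$ at the generic points of the log canonical centers. For klt $X$, this only means that $f_*L\neq0$. These pairs form an algebraic stack $\cP$, which is very far from separated.

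Write $L(t)=L+tIK_X$, where $I$ is sufficiently divisible. Let $P(t)=\chi(L(t))$ and $\sigma(t)=L(t)^n$, where $n=\dim X$. On $\cP$ we have the determinant of cohomology $\lambda(t)$ of $L(t)$, and the Deligne pairing $b(t)=\langle L(t)^{n+1}\rangle$. We call $(X,L)$ \emph{semistable} if, on every test configuration of $(X,L)$ inside $\cP$, the $\bQ$-line bundle
\begin{equation}\label{E:intro}
\frac{b(\ell)}{(n+1)\,\sigma(\ell)}-\frac{\lambda(m)}{P(m)}
\end{equation}
has nonnegative weight for $\ell\gg m\gg0$. This condition involves no choices.

\begin{introthm}[= Theorem \ref{T:global}]\label{I:main}
The semistable polarized minimal models form an open substack $\cP^{\sst}\subset\cP$. It admits a good moduli space $M$, which is a separated scheme locally of finite type. The closure of every quasi-compact open subscheme of $M$ is projective. In particular, every irreducible component of $M$ is projective.
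\end{introthm}

\begin{rem}
We do not prove that fixing $P$ and $\sigma$ leaves only finitely many irreducible components. This does not affect the next theorem, where one starts from a bounded family.
\end{rem}

\subsection*{Compactifying the moduli of polarized manifolds}

\begin{introthm}[= Theorem \ref{T:klt}]\label{I:klt}
Every klt polarized minimal model is a closed point of $\cP^{\sst}$. Let $\cN\subset\cP$ be a quasi-compact open substack of klt models, with closure $\overline\cN$. Then $\overline\cN\cap\cP^{\sst}$ has a projective good moduli space, which contains the coarse moduli space of $\cN$ as a dense open subscheme.
\end{introthm}

By Matsusaka's theorem, this applies to the polarized manifolds with semiample canonical bundle and fixed Hilbert polynomial $\chi(L^a\otimes\omega_X^b)$, provided that $P\neq0$. This proviso holds after replacing $L$ by a fixed power. Thus a one-parameter family of such manifolds has, after a finite base change, a limit which is a semistable polarized slc minimal model, and this limit is unique up to S-equivalence. For curves we recover Caporaso's compactified universal Picard variety. The stack $\cP^{\sst}$ also contains $(X,\cO_X)$ for every KSBA stable variety $X$; see \S\ref{S:examples}.

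\subsection*{Line bundles on the moduli space}

\begin{introthm}[= Theorem \ref{T:closure}]\label{I:ample}
Let $\cN\subset\cP$ be any quasi-compact open substack. For $I$ sufficiently divisible and $\ell\gg m\gg\delta\gg0$, the $\bQ$-line bundle
\[
\Big(1-\frac{\delta}{m}\Big)\frac{\lambda(\ell)}{P(\ell)}+\frac{\delta}{m}\cdot\frac{b(\ell)}{(n+1)\,\sigma(\ell)}-\frac{\lambda(m)}{P(m)}
\]
descends to an ample $\bQ$-line bundle on the good moduli space of $\overline\cN\cap\cP^{\sst}$.
\end{introthm}

\subsection*{Linear series on minimal models}
As in \cite{HFJR}, we take a GIT quotient of a projective Deligne--Mumford stack of linear series, and we use their polynomial form of $\Theta$-stability \cite{HL22}. Our linear series live on minimal models and may have base points away from the log canonical centers. For curves they are the stable quasimaps to projective space of \cite{MOP11, CKM14}. Their moduli stack is projective by theorems of Birkar \cite{Bir22} and Patakfalvi--Xu \cite{PX17}.

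The main point is to prove that a GIT semistable linear series is complete, so that it disappears from the quotient. For this we view $f_*L$ as a decorated sheaf on the varying base $Z$. We use Simpson's method \cite{Sim94}, as Pandharipande did for curves \cite{Pan96}; see \cite{Cho16} for an earlier approach to line bundles on degenerations in higher dimension. The parameter $\delta$ and the limit $\delta\to\infty$ come from Schmitt's theory of decorated bundles \cite{Sch08}. The essential new ingredient is a bound on the Harder--Narasimhan slopes of such a sheaf that does not depend on $\delta$ (Propositions \ref{P:degree} and \ref{P:slope}).

\subsection{Notation and conventions}
We work over $\bC$. Points of stacks are $\bC$-points, and closures are scheme-theoretic. We write Picard groups additively when convenient. A Deligne--Mumford stack is \textbf{projective} if it is proper with projective coarse space, and ampleness is understood on the coarse space. Good moduli spaces are those of \cite{Alp13}.

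The \textbf{lc centers} of an slc scheme $X$ are its irreducible components and the images of the log canonical centers of its normalization, with the conductor as boundary. A \textbf{divisorial sheaf} is an $S_2$ sheaf that is invertible outside a subset of codimension at least $2$.

Filtrations are decreasing, finite, and indexed by $\bQ$. Their jumps are called weights. All invariants of filtrations below are homogeneous of degree one in the weights, so the weights may be assumed to be sufficiently divisible integers.

\section{The stack of polarized minimal models}

\subsection{Families}

\begin{defn}
Let $X$ be a connected projective slc scheme such that $K_X$ is semiample, and let $f\colon X\to Z$ be the associated contraction. A map from a sheaf to a divisorial sheaf $L$ \textbf{generates $L$ at the lc centers} if, at the generic point of each lc center, $L$ is invertible and the map is surjective. We call $(X,L)$ a \textbf{polarized minimal model} if $L$ is $\bQ$-Cartier and $f$-ample, and $f^*f_*L$ generates $L$ at the lc centers.
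\end{defn}

\begin{defn}
A \textbf{family} of polarized minimal models is a flat projective morphism $\pi\colon X\to T$ with a sheaf $L$ such that:
\begin{enumerate}
\item the geometric fibers are polarized minimal models;
\item all reflexive powers $L^{[j]}$ and $\omega_{X/T}^{[j]}$ are flat and commute with base change;
\item locally on $T$, some $\omega_{X/T}^{[I]}$ with $I>0$ is invertible and $\pi$-generated.
\end{enumerate}
Any $I$ as in (3) is called an \textbf{index}. We denote the resulting stack by $\cP$.
\end{defn}

\begin{lem}\label{L:basechange}
For every family, the sheaves $\pi_*\omega_{X/T}^{[j]}$ with $j\geq1$ are locally free and commute with base change. Hence the relative contraction $f\colon X\to Z$ commutes with base change, and being an index is an open condition that can be checked on fibers. Moreover $R^if_*L=0$ for $i>0$, and $f_*L$ is $T$-flat and commutes with base change.
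\end{lem}

\begin{proof}
Work near a point of $T$, and let $J\geq j$ be an index. A general section of $\omega_{X/T}^{[J]}$ defines a cyclic cover $\Spec_X\bigoplus_{i=0}^{J-1}\omega_{X/T}^{[-i]}$. It is flat over $T$ with slc fibers, so the higher direct images of its structure sheaf are locally free \cite[\S2.5]{Kol23}. Thus $R^n\pi_*\omega_{X/T}^{[1-j]}$ is locally free, where $n$ is the relative dimension. It commutes with base change, and by relative duality its dual is $\pi_*\omega_{X/T}^{[j]}$.

On each fiber, $L$ is locally over $Z$ the sheaf of a $\bQ$-Cartier Weil divisor containing no component of the conductor, and $L-K_X$ is $f$-ample. These are the hypotheses of the slc vanishing theorem \cite[Thm.~1.7]{Fuj14}, which gives $R^if_*L=0$ on each fiber. The last assertion follows by cohomology and base change.
\end{proof}

\begin{prop}
The stack $\cP$ is algebraic and locally of finite type.
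\end{prop}

\begin{proof}
By Lemma \ref{L:basechange}, $\cP$ is covered by the open substacks on which $I$ is an index and $A=L\otimes\omega^{[I]}$ is ample. Families of projective reduced $S_2$ schemes with an ample $\bQ$-Cartier divisorial sheaf $A$, all of whose reflexive powers commute with base change, form an algebraic stack locally of finite type \cite{AH11}. The theory of hulls \cite[Ch.~9]{Kol23} represents by a monomorphism of finite type the conditions that the fibers are slc, that $\omega^{[I]}$ is invertible, and that (2) holds for $\omega$. The same is true of the condition that $R^n\pi_*\omega^{[1-I]}$ is locally free. Once this is imposed, generation of $\omega^{[I]}$ is open.

It remains to see that generation at the lc centers is open. If it holds on a fiber, then for $m\gg0$ some section of $L\otimes\omega^{[mI]}$ on that fiber has a zero divisor $D$ containing no lc center. Equivalently, $(X,\varepsilon D)$ is slc for small $\varepsilon>0$. The section lifts to nearby fibers, and the slc condition is open.
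\end{proof}

\begin{lem}\label{L:crepant}
Let $X$ and $X'$ be the total spaces of two families over a smooth pointed curve $(C,0)$, and suppose that they are isomorphic over $C\setminus0$. Then $\pi_*\omega_{X/C}^{[j]}=\pi'_*\omega_{X'/C}^{[j]}$ for all $j\geq0$. Consequently $X$ and $X'$ are crepant birational, have the same base $Z$, and have the same indices.
\end{lem}

\begin{proof}
The pair $(X,X_0)$ is slc. A section of $\omega_{X/C}^{[j]}$, viewed as a section of $j(K_X+X_0)$, therefore has a pole of order at most $j$ along every divisor over $X$. Applying this to the components of $X'_0$, we see that it is a regular section of the $S_2$ sheaf $\omega_{X'/C}^{[j]}$. By symmetry the direct images agree. For divisible $j$ they generate both pluricanonical sheaves, which gives crepancy and the equality of the bases. Finally, $I$ is an index exactly when the sections of degree $I$ have no common zero on $Z$.
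\end{proof}

\subsection{Semistability}

\begin{notn}
Given an index $I$, let $\cO_Z(1)$ be the line bundle whose pullback is $H=IK_X$. Put $L(t)=L+tH$ and
\[
F=f_*L,\qquad d=\dim Z,\qquad k=n-d.
\]
The polynomials $P(t)=\chi(L(t))=\chi(F(t))$ and $\sigma(t)=L(t)^n$ have degree $d$ and are locally constant in families. We set $\lambda(t)=\det R\pi_*L(t)$. We let $b(t)$ be the Deligne pairing of $n+1$ copies of the $\bQ$-line bundle $L(t)$, so that $c_1(b(t))=\pi_*(L(t)^{n+1})$. Changing $I$ only rescales $t$.
\end{notn}

A \textbf{test configuration} of $(X,L)$ is a morphism $\bA^1/\bG_m\to\cP$ together with an identification of the fiber over $1$ with $(X,L)$. We write it as an equivariant family $(\cX,\cL)$ over $\bA^1=\Spec\bC[\tau]$. Gluing in the trivial family at $\infty$ gives $(\overline\cX,\overline\cL)\to\bP^1$. The \textbf{weight} of a line bundle on $\cP$ is its degree on this $\bP^1$. Put
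\[
e(t)=\frac{\wt b(t)}{(n+1)\,\sigma(t)},\qquad u(t)=\frac{\wt\lambda(t)}{P(t)}.
\]
By Lemma \ref{L:crepant}, the base of $\overline\cX$ is $Z\times\bP^1$, and $H$ is pulled back from $Z$. Hence $H^{d+1}=0$, and comparing coefficients of $t^d$ gives
\begin{equation}\label{E:einfty}
e(\infty)=\frac{\overline\cL^{\,k+1}\cdot H^d}{(k+1)\,L^k\cdot H^d}.
\end{equation}

\begin{defn}\label{D:ss}
The pair $(X,L)$ is \textbf{semistable} if every test configuration has the following property: for all sufficiently large $m$, we have $e(\ell)\geq u(m)$ for all $\ell$ that are sufficiently large in terms of $m$.
\end{defn}

\section{Moduli of linear series on minimal models}

\subsection{Stable minimal models}
A \textbf{stable minimal model} is a pair $(X,D)$, where $X$ is connected, projective and slc, $K_X$ is semiample, and $D$ is an effective $f$-ample $\bQ$-Cartier Weil divisor containing no lc center. For small $\varepsilon>0$ the pair $(X,\varepsilon D)$ is then KSBA stable. The \textbf{fiber volumes} of a divisor class are its volumes on the general fibers of $f$ over the irreducible components of $Z$.

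\begin{thm}[{Birkar \cite[Thms.~1.12 and 1.14]{Bir22}}]\label{T:birkar}
Fix $n$, the intersection numbers $K_X^i\cdot D^{n-i}$, and a finite set $\Gamma\subset\bQ_{>0}$ containing the fiber volumes of $D$.
\begin{enumerate}
\item The stable minimal models with these invariants are bounded: the pairs $(X,\cO_X(D))$ lie in a quasi-compact open substack of $\cP$.
\item After a finite base change, a family of them over a punctured smooth curve extends to a family of stable minimal models with the same invariants. For the extension, $(X,\cO_X(D))$ is a family in $\cP$.
\end{enumerate}
\end{thm}

\begin{rem}
The families in \cite{Bir22} are locally stable families over reduced bases, with semiampleness imposed on fibers. In (1), they become families in our sense after stratifying a parameter space. In (2), reflexive powers commute with base change by \cite[Thm.~7.20]{Kol13}. The canonical class is relatively nef and generically semiample, and all lc centers dominate the curve. It is therefore relatively semiample on the normalization by \cite[Thm.~1.1]{HX13}, and then on $X$ by \cite{HX16}.
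\end{rem}

\begin{lem}\label{L:gamma}
Let $\cN\subset\cP$ be a quasi-compact open substack. The fiber volumes of $L$, for $(X,L)\in\overline\cN$, lie in a finite set.
\end{lem}

\begin{proof}
By generic flatness and Noetherian induction, the fiber volumes on $\cN$ form a finite set $\Gamma$. A point of $\overline\cN$ is the special fiber of a family over a curve whose other fibers lie in $\cN$. For $m\gg0$, a general section of $L(m)$ makes this a family of stable minimal models near the special fiber. Twisting does not change fiber volumes. By Theorem \ref{T:birkar}(2) and uniqueness of KSBA limits, the special fiber has its fiber volumes in $\Gamma$.
\end{proof}

\subsection{Projectivity}

\begin{defn}
Let $V$ be a finite-dimensional vector space. The stack $\cS(V)$ of \textbf{linear series} parametrizes triples $(X,L,s)$, where $(X,L)\in\cP$ and $s\colon V\otimes\cO_X\to L$ generates $L$ at the lc centers of every fiber.
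\end{defn}

We do not require $V\to H^0(L)$ to be injective. The morphism $\cS(V)\to\cP$ is representable and of finite type, and $\GL(V)$ acts on $\cS(V)$ over $\cP$.

\begin{prop}\label{P:series}
The closure of a quasi-compact open substack of $\cS(V)$ is a projective Deligne--Mumford stack, on which $b(t)$ is ample for all $t\gg0$. Moreover $\cS(V)$ is separated.
\end{prop}

\begin{proof}
For $v\in V$, let $D_v$ be the zero divisor of $s(v)$. For general $v$, the pair $(X,D_v)$ is a stable minimal model, and $s(v)$ identifies $L$ with $\cO_X(D_v)$. Hence automorphism groups are finite. The closure is of finite type by Lemma \ref{L:gamma} and Theorem \ref{T:birkar}(1).

\smallskip\noindent\emph{Separatedness.} Given two families over a pointed curve, choose $v$ general for both special fibers. An isomorphism over the punctured curve extends to the stable families $(X,\varepsilon D_v)$, and hence to the triples.

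\smallskip\noindent\emph{Existence of limits.} Consider a family over a punctured curve, and let $(X^\nu,\Delta)$ be its normalization with the conductor. After a finite base change, choose a semistable model $W$ of a log resolution of $X^\nu$ on which the moving part of $V$ is free. We arrange that $W_0$, together with the closures of $\Delta$, of the exceptional divisors and of the fixed components of $V$, has simple normal crossings. For general $v$, the corresponding moving divisor on $W$ is transverse to all strata.

Extend $(X,D_v)$ by Theorem \ref{T:birkar}(2). The normalization of the extension is the relative canonical model of $W$, with boundary the strict transform of $\Delta+\varepsilon D_v$ plus the reduced horizontal exceptional divisor. Each component of the special fiber $X_0$ is therefore birational to a component of $W_0$, and this is unaffected by further base change. At the generic point of such a component, all the functions $s(v')/s(v)$ are regular. Since $\cO_X(D_v)$ is $S_2$, every $s(v')$ extends to a section of it. The section $s(v)$ generates at the lc centers of $X_0$, so we have a limit in $\cS(V)$.

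\smallskip\noindent\emph{Ampleness.} We may check ampleness on a finite cover $T$ of the closure by a normal scheme. Let $\bP$ be the space of lines in $V$, and fix a smooth hypersurface $B\subset\bP$ such that $K_\bP+\frac12B$ is ample. The map $s$ defines a divisor $\cD\subset X\times\bP$ of class $L\boxtimes\cO(1)$. The lc centers of $(X\times\bP,\frac12X\times B)$ are the products of the lc centers of $X$ with $\bP$, and $\cD$ contains none of them. So for all small $\varepsilon>0$,
\[
\big(X\times\bP,\ \tfrac12X\times B+\varepsilon\cD\big)
\]
is a family of KSBA stable pairs over $T$.

We claim that each isomorphism class occurs finitely often in this family. An isomorphism between two fibers preserves $X\times B$, which is the union of the boundary components of coefficient at least $\frac12$. It therefore covers one of the finitely many automorphisms of $(\bP,B)$. If it covers the identity, it is given by a morphism $\bP\to\Isom(X,X')$. This morphism is constant, because an algebraic group contains no complete rational curve. The two triples are then isomorphic, which proves the claim.

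For a stable family with finite isomorphism classes over a proper normal base, the pushforward of the top power of the relative log canonical class is ample \cite[Thm.~1.2]{PX17}. Here that class is $(K_{X/T}+\varepsilon L)\boxtimes\cO(c)$ with $c>0$. The pushforward is thus a positive multiple of $\pi_*\big((K_{X/T}+\varepsilon L)^{n+1}\big)$.
\end{proof}

\begin{cor}\label{C:bases}
Let $\cN\subset\cP$ be a quasi-compact open substack. The points of $\overline\cN$ have a common index, and their polarized bases $(Z,\cO_Z(1))$ form a bounded family.
\end{cor}

\begin{proof}
We may assume that $P$ is constant on $\cN$. Choose $m$ such that $F$ is $m$-regular on $\cN$, and let $\dim V=P(m)$. The triples $(X,L(m),s)$ with $(X,L)\in\cN$ and $V\cong H^0(L(m))$ form a quasi-compact open substack of $\cS(V)$. Its closure is proper, so it has a common index and bounded bases. A family over a curve whose general fiber lies in $\cN$ has, after a base change, a second limit in this closure. We conclude by Lemma \ref{L:crepant}.
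\end{proof}

\subsection{Test configurations and filtrations}
Let $(X,L,s)\in\cS(V)$, and let $\cF$ be a filtration of $V$ with sufficiently divisible weights. By Proposition \ref{P:series}, the corresponding one-parameter orbit has a unique equivariant limit. (For the passage from the coarse space to the stack, see the proof of \cite[Thm.~A.6]{HFJR}.) In other words, there is a unique test configuration $(\cX,\cL)$ of $(X,L)$ with the following property:
\begin{quote}
the sections $\tau^{-a}s(v)$, for $v\in\cF^a$, extend to $\cL$ and generate it at the lc centers of $\cX_0$.
\end{quote}

More generally, let $\varphi\colon E\to F$ be a map of coherent sheaves on $Z$ such that $f^*E$ generates $L$ at the lc centers. Let $\cG$ be a filtration of $E$. Apply the above to $H^0(\cG(m))$ for $m\gg0$, and untwist. We obtain the unique test configuration such that the Rees sheaf $\bigoplus\tau^{-a}\cG^a$ maps to $f_*\cL$ and generates $\cL$ at the lc centers of $\cX_0$. If $V\otimes\cO_Z(-m)\to E$ is surjective, then a filtration of $V$ and the filtration of $E$ that it generates give the same test configuration.

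\begin{notn}
We write $e_\cG(t)$ for the function $e(t)$ of this test configuration, and we set $e(\cG)=e_\cG(\infty)$. If $E$ has Hilbert polynomial $P$, we also put
\[
u_\cG(t)=\frac{1}{P(t)}\sum_a a\,\chi\big(\mathrm{gr}^a_\cG(t)\big),\qquad \rho(\cG)=u_\cG(\infty),\qquad w(\cG)=e(\cG)-\rho(\cG).
\]
For a subsheaf $G\subset E$, we denote by $[G]$ the filtration with weight $1$ on $G$ and weight $0$ on $E/G$.
\end{notn}

\begin{lem}\label{L:criterion}
The pair $(X,L)$ is semistable if and only if every filtration $\cG$ of $F$ satisfies:
\begin{enumerate}
\item[(a)] $e(\cG)\geq u_\cG(t)$ for $t\gg0$;
\item[(b)] if $u_\cG$ is identically equal to $e(\cG)$, then $e_\cG(t)\geq e(\cG)$ for $t\gg0$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $e_\cG$ and $u_\cG$ are rational functions, (a) and (b) together say that $e_\cG(\ell)\geq u_\cG(m)$ for $\ell\gg m\gg0$. For any test configuration, $f_*\cL$ is a flat equivariant sheaf on $Z\times\bA^1$, hence the Rees sheaf of a filtration $\cG'$ of $F$. By Lemma \ref{L:basechange}, the test configuration is the one attached to $\cG'$, and $u=u_{\cG'}$. This proves that the conditions are sufficient. If the test configuration is attached to a filtration $\cG$, then $\cG^a\subset\cG'^a$ for all $a$. So $u_\cG(t)\leq u(t)$ for $t\gg0$, which proves that they are necessary.
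\end{proof}

\section{Boundedness}

\begin{notn}\label{N:setup}
Fix a quasi-compact open substack $\cN\subset\cP$ on which $n$, $P$ and $\sigma$ are constant, and let $\cC=\overline\cN$. In general $\cC$ is not quasi-compact. Using Corollary \ref{C:bases}, fix an index $I$ on $\cC$ such that $\cO_Z(1)$ is always very ample. Let $\Gamma$ be the finite set of Lemma \ref{L:gamma}. The letter $C$ denotes constants that depend only on these data.

A \textbf{generating sheaf} consists of a point $(X,L)\in\cC$ and a map $\varphi\colon E\to F$, such that $E$ has Hilbert polynomial $P$ and $f^*E$ generates $L$ at the lc centers. The multiplicity $r(G)$ and slope $\mu(G)$ of a $d$-dimensional sheaf are defined by
\[
\chi(G(t))=r(G)\Big(\frac{t^d}{d!}+\mu(G)\frac{t^{d-1}}{(d-1)!}+\cdots\Big).
\]
We write $r$ and $\mu$ for the values given by $P$. Pure means pure of dimension $d$. Whenever slopes appear, we assume that $d\geq1$.
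\end{notn}

\subsection{Weights on the general fiber}
Let $\cY\subset\cS(\bC^r)$ be the open and closed substack of triples $(Y,L,s)$ with $\dim Y=k$, $K_Y\sim_\bQ0$ and $L^k\in\Gamma$. It is projective by Theorem \ref{T:birkar} and Proposition \ref{P:series}. Fix an integer $t_0>0$ so large that $(Y,D_v/t_0)$ is slc for every point of $\cY$ and general $v$, and that
\[
\cE=\frac{\langle(L+t_0K_Y)^{k+1}\rangle}{(k+1)\,L^k}
\]
is ample. By \eqref{E:einfty}, the weight of $\cE$ on a test configuration is its invariant $e(\infty)$.

Embed the coarse space of $\cY$ by a multiple of $\cE$, using eigenvectors of the diagonal torus as coordinates. On the quotient by this torus, $\bC^r$ becomes a sum of line bundles $A_1,\dots,A_r$. Each coordinate becomes a section of a multiple of $\cE-\sum\chi_iA_i$, for some $\chi\in\bQ^r$. Let $S(y)$ be the set of those $\chi$ whose coordinate does not vanish at $y\in\cY$. For the filtration of $\bC^r$ with weights $a=(a_i)$ on the standard basis, the Hilbert--Mumford formula reads
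\begin{equation}\label{E:HM}
e_y(a)=\max_{\chi\in S(y)}\langle\chi,a\rangle.
\end{equation}

Now take a generating sheaf. Choose a finite map $\nu\colon Z\to\bP^d$ with $\nu^*\cO(1)=\cO_Z(1)$, and put $g=\nu\circ f$. For general $p\in\bP^d$, let $Y_j$ be the connected components of $g^{-1}(p)$. Their number is $\deg Z$, which is bounded. By Bertini's theorem they are slc, and their lc centers are cut out by those of $X$. After choosing a basis of $(\nu_*E)_p\cong\bC^r$, the maps $(\nu_*E)_p\to H^0(Y_j,L)$ define points $y_j\in\cY$. Put $\gamma_j=L^k\cdot Y_j$ and $\gamma=\sum\gamma_j=L^k\cdot H^d$.

\begin{lem}\label{L:fiber}
Let $E$ be a generating sheaf.
\begin{enumerate}
\item For every filtration $\cG$ of $E$ and general $p$, we have $\gamma\, e(\cG)=\sum_j\gamma_j\,e_{y_j}(\cG_p)$.
\item On the filtrations with a given flag of subsheaves of strictly increasing multiplicities, $e$ is the maximum of a set of rational linear forms in the weights. These forms belong to a finite list that depends only on $\cC$.
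\item If $\cG^a\subset\cG'^a$ for all $a$, then $e(\cG)\leq e(\cG')$. Adding a constant to all weights adds that constant to $e$. In particular $0\leq e([G])\leq1$.
\item If $\dim\varphi(G)<d$, then $e([G])=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The test configuration of $\cG$ maps to $\bP^d\times\bA^1$. Apply Bertini's theorem to its central fiber as well. Its restriction over $p\times\bA^1$ is then the disjoint union of the test configurations of the $y_j$ attached to $\cG_p$. So (1) follows from \eqref{E:einfty}, and (2) follows from (1) and \eqref{E:HM}. In (4), the subspace $G_p$ maps to zero, so these test configurations are trivial.

A shift of the weights twists $\cL$ by a multiple of $\cX_0$. It remains to prove monotonicity for one $y_j$. Map $\bC^r\oplus\bC^r$ to $H^0(Y_j,L)$ by the sum. Filter the first summand by $\cG_p$, and the second by $\cG'_p$ with $x$ added to its weights. The resulting invariant is a convex function of $x$, by \eqref{E:HM} for $\bC^{2r}$. It depends only on the image filtration. Hence it equals $e_{y_j}(\cG_p)$ for $x\ll0$, and $e_{y_j}(\cG'_p)$ for $x=0$. A convex function that is constant near $-\infty$ is nondecreasing.
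\end{proof}

\subsection{The slope estimate}

\begin{prop}\label{P:degree}
Let $E$ be a pure generating sheaf. Let $0=E_0\subset\dots\subset E_s=E$ be its Harder--Narasimhan filtration, with slopes $\mu_1>\dots>\mu_s$. If $\cG$ gives $E_i/E_{i-1}$ the weight $\mu_i$, then $e(\cG)\leq C$.
\end{prop}

\begin{proof}
\emph{Step 1: restriction to a line.} Let $\Lambda\subset\bP^d$ be a general line. The Harder--Narasimhan slopes of $\nu_*(E_i/E_{i-1})$ differ from $\mu_i$ by a bounded amount. By the Grauert--M\"ulich theorem, so do the degrees of the summands of its restriction to $\Lambda$; see \cite[\S\S3.1, 3.3]{HL10}. Hence $\nu_*E_i|_\Lambda$ is globally generated after twisting by $\cO(-\lfloor\mu_i-C\rfloor)$. We can therefore choose an injection
\[
\bigoplus_{h=1}^r\cO_\Lambda(a_h)\longrightarrow\nu_*E|_\Lambda
\]
which is generically adapted to the flag, with $a_h=\lfloor\mu_i-C\rfloor$ for the summands belonging to $E_i/E_{i-1}$. Use it as a basis at a general point $p\in\Lambda$. By Lemma \ref{L:fiber}, it suffices to bound $\sum\gamma_je_{y_j}(a)$ from above.

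\smallskip\noindent\emph{Step 2: stable reduction of the fibers.} Put $X_\Lambda=g^{-1}(\Lambda)$. Since $\cY$ is proper, there is a finite cover $B\to\Lambda$ by a smooth curve, of some degree $q$, with the following property. Each connected component of the geometric generic fiber of $X_\Lambda\to\Lambda$ extends to a morphism $B\to\cY/\bG_m^r$, under which $A_h$ is the pullback of $\cO_\Lambda(a_h)$. Let $(\mathfrak Y_j,L_j)\to B$ be the corresponding families.

For $\chi\in S(y_j)$, a multiple of $\cE-\sum\chi_hA_h$ has a nonzero section on $B$. So $\deg_B\cE\geq q\,e_{y_j}(a)$ by \eqref{E:HM}. With $N_j=L_j+t_0K_{\mathfrak Y_j/B}$, this says that
\begin{equation}\label{E:lower}
\sum_jN_j^{k+1}\geq q(k+1)\sum_j\gamma_j\,e_{y_j}(a).
\end{equation}

\smallskip\noindent\emph{Step 3: comparison with $X_\Lambda$.} Put $N=L+t_0K_{X_\Lambda/\Lambda}$. Let $X'$ be a component of the normalization of $X_\Lambda\times_\Lambda B$ that dominates $B$. It has the same generic fiber as a normalized component of some $\mathfrak Y_j$. On a common resolution, the difference of the pullbacks of $N$ and $N_j$ is a vertical $\bQ$-divisor $R$. We claim that $R\geq0$. The divisor $-R$ is nef over $X'$. By the negativity lemma, it is enough to consider a prime divisor $\Pi\subset X'$, lying over a point $x\in B$.

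Let $\eta$ be a nonzero rational relative $k$-form, and let $o$ be its order along $\Pi$ as a section of $K_{X'/B}$. Let $v$ be a general local section of $\bigoplus A_h$ at $x$. We compare the orders along $\Pi$ of $s(v)\eta^{t_0}$ as a rational section of $N$ and of $N_j$.

The section $s(v)$ of $L$ is regular on $X'$. The pullback of $K_{X_\Lambda/\Lambda}$ exceeds $K_{X'/B}$ by an effective divisor, made of the conductors of the normalizations before and after base change. So the order as a section of $N$ is at least $t_0o$.

On the other side, $(\mathfrak Y_j,D_v/t_0+\mathfrak Y_{j,x})$ is slc near $\mathfrak Y_{j,x}$ by inversion of adjunction, and $\ord_\Pi\mathfrak Y_{j,x}\geq1$. Thus $\Pi$ has nonnegative discrepancy with respect to $(\mathfrak Y_j,D_v/t_0)$. This says that the order as a section of $N_j$ is at most $t_0o$. The claim follows.

Both $N$ and $N_j$ are nef over $B$. On the common resolution we get
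\[
N^{k+1}-N_j^{k+1}=\sum_{i=0}^kR\cdot N^i\cdot N_j^{k-i}\geq0.
\]
On the components of $X_\Lambda$ that do not dominate $\Lambda$, the class $N$ is ample. Summing over all components gives $\sum_jN_j^{k+1}\leq q\,N^{k+1}\cdot X_\Lambda$. By adjunction, $K_{X_\Lambda/\Lambda}\sim_\bQ(d+1+1/I)H$. So $N^{k+1}\cdot X_\Lambda$ is determined by $\sigma$, and \eqref{E:lower} finishes the proof.
\end{proof}

\begin{prop}\label{P:slope}
There is a constant $C_0$ with the following property. If $E$ is a pure generating sheaf with $\mu_{\max}(E)>C_0$, then $E$ has a filtration $\cG$ by members of its Harder--Narasimhan flag such that
\[
w(\cG)\leq0\qquad\text{and}\qquad u_\cG(t)>\rho(\cG)\ \text{ for }t\gg0.
\]
For given slopes $\mu_i$, only finitely many weight vectors are needed.
\end{prop}

\begin{proof}
Let $r_i=r(E_i/E_{i-1})$, and give $\bR^s$ the inner product $(a,a')=\sum r_ia_ia'_i/r$. Put $h=(\mu_i-\mu)_i$. The filtration with weights $a_1\geq\dots\geq a_s$ satisfies
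\begin{equation}\label{E:expansion}
u_a(t)=\rho(a)+\frac{d\,(a,h)}{t}+O(t^{-2}).
\end{equation}
We have $\rho(h)=0$, so $w(h)\leq C$ by Proposition \ref{P:degree}.

Consider the cone $\Sigma=\{a: a_1\geq\dots\geq a_s,\ w(a)\leq0\}$. By Lemma \ref{L:fiber}(2), it is defined by one of finitely many systems of rational linear inequalities. The distance from a point to the solution set of such a system is at most a constant times the largest violation of an inequality \cite{Hof52}. So the point $h'\in\Sigma$ nearest to $h$, which is rational, satisfies $\|h-h'\|\leq C$. If $\mu_1$ is large, then $h'\neq0$. Since $\Sigma$ is a convex cone, $(h',h)=\|h'\|^2>0$. The weights $h'$ give the required filtration by \eqref{E:expansion}.
\end{proof}

\begin{cor}\label{C:bounded}
There is a quasi-compact open substack $\cU\subset\cC$ containing every $(X,L)$ that has a pure generating sheaf with $\mu_{\max}\leq C_0$. If $(X,L)\in\cC$ is semistable, then $F$ is pure and $(X,L)\in\cU$.
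\end{cor}

\begin{proof}
Pure sheaves on a bounded family of bases, with fixed Hilbert polynomial and with $\mu_{\max}$ bounded above, are bounded \cite[Thm.~3.3.7]{HL10}. So there is a fixed $m_0$ such that $E(m_0)$ is globally generated. A general section of it gives a stable minimal model $(X,D)$ with $\cO_X(D)\cong L(m_0)$, and Theorem \ref{T:birkar}(1) applies.

Suppose that $(X,L)$ is semistable. A nonzero subsheaf $G\subset F$ of dimension less than $d$ would have $e([G])=0<u_{[G]}(t)$ for $t\gg0$. So $F$ is pure. The filtration of Proposition \ref{P:slope} violates Lemma \ref{L:criterion}(a), so $\mu_{\max}(F)\leq C_0$.
\end{proof}

\begin{lem}\label{L:kempf}
There is a bounded family of filtrations, with finitely many weight vectors, with the following property. If $(X,L)\in\cU$ and $F$ has a filtration with $w<0$, then it has such a filtration in this family.
\end{lem}

\begin{proof}
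By Lemma \ref{L:fiber}(1), $w(\cG)$ is the Hilbert--Mumford weight of $\cG_p$ at the point $(y_j)_j$ of a product of copies of $\cY$. Here $\GL_r$ acts diagonally, and the linearization is $\sum(\gamma_j/\gamma)\cE_j-\frac1r\det$.

By Noetherian induction, it suffices to treat a dense open subset of an integral finite type scheme $T\to\cU$. We may assume that $\nu$ is defined over $T$. Consider the point $(y_j)_j$ over the geometric generic point of $\bP^d_T$. If it is GIT semistable, then openness of semistability shows that $w\geq0$ for all filtrations on the fibers over a dense open subset of $T$.

Otherwise, take Kempf's optimal destabilizing filtration \cite{Kem78}. By uniqueness it is defined over the function field of $\bP^d_T$. For the same reason it is preserved by the units of the generic stalk of $\nu_*\cO_Z$, which act on each $H^0(Y_j,L)$ by scalars and so fix each $y_j$. It is thus the generic stalk of a filtration of $F$ by $\cO_Z$-submodules. Over a dense open subset of $T$, this filtration is flat and has a constant negative value of $w$.
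\end{proof}

\section{Projective moduli spaces of polarized minimal models}

We keep Notation \ref{N:setup}. Purity of $F$ is an open condition \cite[Prop.~2.3.1]{HL10}, and it holds at semistable points. Removing the impure points from $\cN$ does not change $\cC$ over the pure locus. So we assume that $F$ is pure on $\cN$.

\subsection{The GIT problem}
Choose $m$ such that $F$ is $m$-regular on $\cN$ and on $\cU$, and let $\dim V=P(m)$. Consider the stack of tuples
\[
\big(X,\ L,\ V\otimes\cO_Z(-m)\twoheadrightarrow E,\ \varphi\colon E\to F\big),
\]
where $I$ is an index, $E$ is flat with Hilbert polynomial $P$, and $f^*E$ generates $L$ at the lc centers. By Lemma \ref{L:basechange}, it is a closed substack of a relative Quot scheme over the stack of linear series $(X,L(m),s)$ of index $I$.

Call a tuple \textbf{complete} if $\varphi$ is an isomorphism, $F$ is $m$-regular and $V\cong H^0(F(m))$. The complete tuples form an open substack, which is a $\GL(V)$-torsor over an open substack of $\cP$. Let $\cQ$ be the closure of the complete tuples over $\cN$, and let $\cQ^\circ\subset\cQ$ be the complete locus. Closures commute with smooth base change. Hence $\cQ^\circ/\GL(V)$ is the open substack of $\cC$ where $F$ is $m$-regular. By Proposition \ref{P:series} and Corollary \ref{C:bases}, $\cQ$ is a projective Deligne--Mumford stack.

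Let $0<\delta<m$ be an integer and put $\theta=\delta/m$. Let $\cV$ be the tautological bundle on $\cQ/\GL(V)$, and let $\lambda_E(\ell)$ be the determinant of cohomology of $E(\ell)$. Define
\[
\cA(\ell)=(1-\theta)\frac{\lambda_E(\ell)}{P(\ell)}+\theta\,\frac{b(\ell)}{(n+1)\,\sigma(\ell)}-\frac{\det\cV}{P(m)}.
\]

\begin{lem}
For $\ell\gg0$, the $\bQ$-line bundle $\cA(\ell)$ is ample on $\cQ$.
\end{lem}

\begin{proof}
For a locally stable family over a smooth projective curve, $\pi_*\omega^{[j]}$ is nef whenever $\omega^{[j]}$ is invertible and $\pi$-generated \cite[Thm.~1.11]{Fuj18}. For $\ell\gg0$, the direct image of $E(\ell)$ is a quotient of $V\otimes\pi_*\omega^{[I(\ell-m)]}$. So $\lambda_E(\ell)$ is nef on $\cQ$. It is also relatively ample over the image of $\cQ$ in $\cS(V)$, on which $b(\ell)$ is ample. Every positive combination of the two is therefore ample. Finally, $\cV$ is trivial on $\cQ$.
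\end{proof}

Let $\cF$ be a filtration of $V$, let $\av(\cF)$ be the average of its weights, and let $\cG$ be the filtration of $E$ that it generates. The corresponding weight of $\cA(\ell)$ is
\begin{equation}\label{E:weight}
(1-\theta)\,u_\cG(\ell)+\theta\,e_\cG(\ell)-\av(\cF).
\end{equation}
A point of $\cQ$ is \textbf{GIT semistable} if, for every $\cF$, this is nonnegative for $\ell\gg0$. After clearing denominators, we may apply the GIT theorem for polynomial linearizations on projective Deligne--Mumford stacks \cite[Thm.~A.6]{HFJR}. It states that the GIT semistable points form an open substack $\cQ^{\sst}$, that $\cQ^{\sst}/\GL(V)$ has a projective good moduli space, and that $\cA(\ell)$ descends to an ample class on it for $\ell\gg0$.

Letting $\ell\to\infty$ in \eqref{E:weight}, we see that a GIT semistable point satisfies
\begin{equation}\label{E:W}
W(\cF):=\theta\,w(\cG)+\rho(\cG)-\av(\cF)\geq0\qquad\text{for all }\cF.
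\end{equation}
Suppose that $V=H^0(E(m))$ and that $\cG$ is a filtration with $m$-regular steps. Then $\cF=H^0(\cG(m))$ generates $\cG$, and
\begin{equation}\label{E:Wreg}
W(\cF)=\theta\,w(\cG)+\rho(\cG)-u_\cG(m).
\end{equation}
If $\cG$ varies in a bounded family with finitely many weight vectors, then $\rho(\cG)-u_\cG(m)=O(1/m)$ uniformly.

We will also use the Le Potier--Simpson estimate \cite[Thm.~3.3.1]{HL10}. For a pure slope semistable sheaf $G$ with $r(G)\leq r$, it says that
\begin{equation}\label{E:LPS}
h^0(G(m))\leq\frac{r(G)}{d!}\max\{0,\ \mu(G)+m+C\}^d.
\end{equation}

\subsection{Semistable linear series are complete}

\begin{prop}\label{P:complete}
For $\delta\gg0$, and for $m$ sufficiently large in terms of $\delta$, every GIT semistable point of $\cQ$ is complete and lies over a point of $\cU$ at which $F$ is pure.
\end{prop}

\begin{proof}
Suppose first that $d=0$. Then $E(m)=V$ and $h^0(L(m))=\dim V$. If $\ker\varphi\neq0$, then $[\ker\varphi]$ has $e=0$ and $W<0$. So $\varphi$ is an isomorphism, and we may take $\cU=\cC$ by Theorem \ref{T:birkar}(1). From now on let $d\geq1$.

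\smallskip\noindent\emph{Step 1: $E$ is pure and $V=H^0(E(m))$.} The sheaf $E$ is a flat limit of pure sheaves. View it on a projective space containing $Z$. By \cite[Prop.~4.4.2]{HL10}, there is a pure sheaf $E'$ with Hilbert polynomial $P$, and a map $E\to E'$ whose kernel has dimension less than $d$.

If $V'\subset V$ generates $G\subset E$, then \eqref{E:W} gives
\begin{equation}\label{E:subspace}
\frac{\dim V'}{P(m)}\leq(1-\theta)\frac{r(G)}{r}+\theta\,e([G]).
\end{equation}
For the kernel of $V\to H^0(E'(m))$, the right side vanishes by Lemma \ref{L:fiber}(4). So this map is injective.

Let $G''$ be the last Harder--Narasimhan quotient of $E'$. Apply \eqref{E:subspace} to the kernel of $V\to H^0(G''(m))$. Here $r(G)\leq r-r(G'')$ and $e([G])\leq1$, so
\[
h^0(G''(m))\geq\Big(1-\frac\delta m\Big)\frac{r(G'')}{r}P(m).
\]
For large $m$, comparison with \eqref{E:LPS} gives $\mu(G'')\geq-C-\delta$. Thus $E'$ lies in a bounded family that depends on $\delta$ but not on $m$, and we may assume that it is $m$-regular. Then $V=H^0(E'(m))$ generates $E'(m)$. The map $E\to E'$ is surjective, and it is an isomorphism because the Hilbert polynomials agree.

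\smallskip\noindent\emph{Step 2: $\mu_{\max}(E)\leq C_0$.} Suppose not, and take the filtration of Proposition \ref{P:slope}. By Step 1, for fixed $\delta$ these filtrations form a bounded family with finitely many weight vectors. For large $m$, their steps are $m$-regular and $u_\cG(m)>\rho(\cG)$. Then \eqref{E:Wreg} is negative, a contradiction. It follows that $(X,L)\in\cU$, and that $E$ and $F$ lie in bounded families independent of $\delta$ and $m$.

\smallskip\noindent\emph{Step 3: $\varphi$ is an isomorphism.} By Step 2, the sheaves $G=\ker\varphi$ form a bounded family independent of $\delta$ and $m$. If $G\neq0$, then $r(G)\geq1$ by purity, and $w([G])=-r(G)/r$ by Lemma \ref{L:fiber}(4). Formula \eqref{E:Wreg} gives $W\leq(C-\delta/r)/m$, which is negative for large $\delta$. So $\varphi$ is injective, and its source and target have the same Hilbert polynomial.
\end{proof}

\subsection{Comparison of the two semistability conditions}

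\begin{prop}\label{P:compare}
For $\delta\gg0$, and for $m$ sufficiently large in terms of $\delta$, the following holds. If $(X,L)\in\cU$ and $F$ is pure, then $(X,L)$ is semistable if and only if the complete tuples over it are GIT semistable.
\end{prop}

\begin{proof}
If $d=0$, then \eqref{E:weight} equals $\theta(e(\cG)-u_\cG)$, and there is nothing to prove. Let $d\geq1$.

Suppose that some filtration of $F$ has $w<0$. Then Lemma \ref{L:criterion}(a) fails. GIT semistability also fails for large $\delta$, by \eqref{E:Wreg} applied to the filtration of Lemma \ref{L:kempf}. So we assume that $w\geq0$ for all filtrations of $F$.

\smallskip\noindent\emph{Step 1: reduction to finitely many weight vectors.} Consider a flag of saturated subsheaves $0\neq G_1\subsetneq\dots\subsetneq G_s\subsetneq F$. For $c\in\bQ_{\geq0}^s$, let $\cG(c)$ be the filtration whose weight is $0$ on $F/G_s$ and increases by $c_j$ on entering $G_j$. Put
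\[
\beta(G)=\frac{r(G)}r-\frac{h^0(G(m))}{P(m)},\qquad W^+(c)=\theta\,w(\cG(c))+\sum_jc_j\,\beta(G_j),
\]
and put $U_c(t)=e(\cG(c))-u_{\cG(c)}(t)$.

By Lemma \ref{L:fiber}(2), the orthant is a union of cones on which $w$ is linear. These cones are spanned by nonzero integral vectors from a finite set depending only on $\cC$. We call these vectors \emph{basic}. Both $W^+(c)$ and $U_c$ are linear in $c$ on each cone, and $w$ takes finitely many values on basic vectors.

Let $\cF$ be any filtration of $V$. Shift its lowest weight to $0$, generate, and saturate. Discarding the steps whose saturation is $F$, which does not change $w$, we obtain some $\cG(c)$. Then
\begin{equation}\label{E:WW}
W(\cF)\geq W^+(c),
\end{equation}
with equality if and only if $\cF=H^0(\cG(c)(m))$.

\smallskip\noindent\emph{Step 2: signs on basic vectors.} We claim that, for basic $c$, the number $W^+(c)$ has the same sign as $U_c(t)$ for $t\gg0$. We also claim that if $W^+(c)\leq0$, then the $G_j$ with $c_j>0$ are $m$-regular.

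The slopes $\mu_{\max}(F)$ are bounded on $\cU$. Sum \eqref{E:LPS} over the Harder--Narasimhan factors of a subsheaf $G\subset F$. This gives $\beta(G)\geq-C/m$. It also shows that for every $B$ there is a $B'$ such that, for large $m$, the inequality $\mu(G)\leq-B'$ implies $\beta(G)\geq B/m$.

If $w(\cG(c))>0$, then $U_c(\infty)>0$, and $W^+(c)>0$ once $\delta$ is large. Now suppose that $w(\cG(c))=0$. We have
\[
U_c(t)=\frac dt\sum_jc_j\frac{r(G_j)}r\big(\mu-\mu(G_j)\big)+O(t^{-2}).
\]
Fix $B'$ sufficiently large. If some $G_j$ with $c_j>0$ has slope at most $-B'$, then both signs are positive. Otherwise these $G_j$ are saturated subsheaves with slopes bounded below, so they are bounded by Grothendieck's lemma \cite[Lem.~1.7.9]{HL10}. For large $m$ they are $m$-regular, and then $W^+(c)=U_c(m)$. Only finitely many rational functions $U_c$ occur in this case, so the signs agree for large $m$. This proves both claims.

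\smallskip\noindent\emph{Step 3: conclusion.} Saturating a filtration that is not saturated keeps $e$ fixed and strictly increases $u(t)$ for $t\gg0$. So condition (a) of Lemma \ref{L:criterion} holds for all filtrations if and only if $U_c(t)\geq0$ for all flags, all basic $c$ and $t\gg0$. By Step 2, \eqref{E:Wreg} and \eqref{E:WW}, this is equivalent to $W\geq0$ for all $\cF$.

Assume that these equivalent conditions hold. Write a vector $c$ as a positive combination of basic vectors of one cone. Then $W^+(c)=0$ if and only if $U_c$ is identically zero, and in that case the steps of $\cG(c)$ are $m$-regular. A filtration with $u_\cG$ identically equal to $e(\cG)$ is saturated, by (a). Hence the filtrations with $W(\cF)=0$ are exactly the $\cF=H^0(\cG(m))$ with $u_\cG$ identically equal to $e(\cG)$, and such an $\cF$ generates $\cG$.

For these filtrations, \eqref{E:weight} equals $\theta\,(e_\cG(\ell)-e(\cG))$. For all others it is positive when $\ell\gg0$. So GIT semistability is now equivalent to condition (b) of Lemma \ref{L:criterion}.
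\end{proof}

\subsection{The moduli spaces}

\begin{thm}\label{T:closure}
Let $\cN\subset\cP$ be a quasi-compact open substack. The semistable points of $\overline\cN$ form an open substack $\overline\cN{}^{\sst}$ of finite type, which admits a projective good moduli space. For $I$ sufficiently divisible and $\ell\gg m\gg\delta\gg0$, the $\bQ$-line bundle of Theorem \ref{I:ample} descends to an ample class on it.
\end{thm}

\begin{proof}
We may assume that we are in the setting of this section. By Corollary \ref{C:bounded} and Propositions \ref{P:complete} and \ref{P:compare}, $\cQ^{\sst}$ consists exactly of the complete tuples over the semistable points of $\cC$. So $\cC^{\sst}=\cQ^{\sst}/\GL(V)$. On this stack $\lambda_E(\ell)=\lambda(\ell)$ and $\det\cV=\lambda(m)$.
\end{proof}

\begin{thm}\label{T:global}
The semistable points form an open substack $\cP^{\sst}\subset\cP$. It admits a good moduli space $M$, which is a separated scheme locally of finite type. The closure of every quasi-compact open subscheme of $M$ is projective.
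\end{thm}

\begin{proof}
Openness follows from Theorem \ref{T:closure}. For a quasi-compact open substack $\cN$, let $\psi\colon\overline\cN{}^{\sst}\to\overline M_\cN$ be the good moduli space, and put
\[
\cN'=\psi^{-1}\Big(\overline M_\cN\setminus\psi\big(\overline\cN{}^{\sst}\setminus\cN\big)\Big).
\]
This is an open substack of $\cP^{\sst}$ with a quasi-projective good moduli space. Each fiber of $\psi$ has a unique closed point, and $\cN'$ consists of the semistable points whose closed specialization in $\cP^{\sst}$ lies in $\cN$.

It follows that the substacks $\cN'$ form a directed cover of $\cP^{\sst}$, and that each is saturated in the larger ones. The induced maps of good moduli spaces are therefore open immersions. Their union $M$ is a separated good moduli space of $\cP^{\sst}$. A closed substack induces a closed subscheme of a good moduli space \cite[Lem.~4.14]{Alp13}, so $\overline M_\cN$ is a projective closed subscheme of $M$. Every quasi-compact open subscheme of $M$ lies in one of these.
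\end{proof}

\begin{cor}
After a finite base change, a family of semistable polarized minimal models over a punctured smooth curve extends to a semistable family. Any two such limits have the same image in $M$.
\end{cor}

\begin{proof}
The family lies in some $\overline\cN{}^{\sst}$, whose good moduli space is proper. Existence follows from \cite[Thm.~A.8]{AHH23}, and uniqueness from the separatedness of $M$.
\end{proof}

\begin{thm}\label{T:klt}
Every klt polarized minimal model is a closed point of $\cP^{\sst}$. If $\cN\subset\cP$ is a quasi-compact open substack of klt models, then its coarse moduli space is a dense open subscheme of the projective scheme $\overline M_\cN$.
\end{thm}

\begin{proof}
Let $(\cX,\cL)$ be a test configuration of a klt model $(X,L)$. By Lemma \ref{L:crepant}, every component of $\cX_0$ has log discrepancy $0$ with respect to $(X\times\bA^1,X\times0)$. This pair is plt, so $\cX\dashrightarrow X\times\bA^1$ is an isomorphism in codimension one. Under it, $\cL$ and $L$ differ by a multiple $a$ of the central fiber. Both become relatively ample after adding a multiple of the canonical class, so the map is an isomorphism. Hence $e(t)=u(t)=a$, and $(X,L)$ is semistable.

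By the Hilbert--Mumford criterion, a semistable point degenerates to its closed specialization along a test configuration. So $(X,L)$ is closed in $\cP^{\sst}$. Since the klt condition is open, $(X,L)$ is the only point in its fiber over $M$. Therefore $\cN=\cN'$, and the good moduli space of $\cN$ is a coarse moduli space. It is open and dense in $\overline M_\cN$.
\end{proof}

\subsection{Examples}\label{S:examples}

\begin{ex}[Varieties of general type]
Let $d=n$. The fibers $Y_j$ are points, so $w=0$ for all filtrations of $F$. Condition (a) of Lemma \ref{L:criterion} then says that $f_*L$ is Gieseker semistable on $Z$.

Suppose that $K_X$ is ample and $L=\cO_X$. The proper pure quotients of $\cO_X$ are the sheaves $\cO_{X'}$, where $X'$ is a union of components. Such an $X'$ meets the rest of $X$ in a nonzero divisor, so adjunction gives $\mu(\cO_{X'})>\mu(\cO_X)$. Hence $\cO_X$ is stable, and $(X,\cO_X)\in\cP^{\sst}$ for every KSBA stable variety $X$.
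\end{ex}

\begin{ex}[Curves]
Let $n=d=1$, so that $X$ is a semistable curve of genus $g\geq2$ with stable model $Z$. The sheaf $f_*L$ is pure exactly when each contracted chain is a single rational curve on which $L$ has degree one.

If (a) holds and $u_\cG$ is identically $e(\cG)$, then $\cG$ is the filtration induced by its test configuration. Riemann--Roch and \eqref{E:einfty} give
\[
\wt b(t)=2\wt\lambda(t)+(2g-2)\,e(\cG)=2\,\sigma(t)\,e(\cG).
\]
So (b) follows from (a). The semistable pairs are therefore the quasistable curves with a line bundle whose direct image is slope semistable. These are the balanced line bundles of Caporaso's compactification \cite{Cap94, Pan96}.
\end{ex}

\end{document}
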